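# The rational points on the Atkin–Lehner quotients $X^{pq}/w_q$ of odd discriminant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ and $q$ be distinct odd primes and $X^{pq}$ the Shimura curve of discriminant $pq$. We prove that every rational point of $X^{pq}/w_q$ is special unless $(p,q)$ is $(5,3)$ or $(5,7)$, and we list these points. Both excluded curves have non-special rational points.

**Résumé.** Pour $p$ et $q$ premiers impairs distincts, nous montrons que tous les points rationnels de $X^{pq}/w_q$ sont spéciaux, sauf si $(p,q)=(5,3)$ ou $(5,7)$, et nous en donnons la liste.

## 1. Introduction

Rational points on Atkin–Lehner quotients of Shimura curves have been studied by Clark [Cl], by Rotger, Skorobogatov and Yafaev [RSY], and by Bruin, Flynn, González and Rotger [BFGR]. One motivation is Coleman's finiteness conjecture on endomorphism rings. Consider an abelian surface over $\mathbb Q$ with endomorphism algebra $\mathbb Q(\sqrt m)$, whose geometric endomorphism ring is a maximal quaternion order of discriminant $D$. It gives a rational point on $X^D/w_m$ which is not special, that is, not CM [BFGR].

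We take $D=pq$ odd and $m=q$. Local conditions leave two cases, Ogg's *ramified* and *non-ramified* cases (Proposition 2.1). In the first, Rotger [Ro] and Rotger and de Vera-Piquero [RV] exclude non-special points for certain families by means of Galois representations. In the second, Parent and Yafaev [PY] give a criterion in terms of Gross vectors. Gillibert [Gi] extends this criterion and verifies it for $q>245$ and $p\ge B_q$, with an ineffective bound $B_q$. Padurariu and Schembri [PS] treat the finitely many hyperelliptic $X^D$ from their equations. We settle both cases, with no condition on the size of $p$ or $q$.

**Theorem 1.1.** *Let $p,q$ be distinct odd primes with $(p,q)\ne(5,3),(5,7)$. Every rational point of $X^{pq}/w_q$ is fixed by $w_p$, and is therefore special.*

The exceptions are necessary: $X^{15}/w_3\simeq\mathbb P^1_{\mathbb Q}$, and $X^{35}/w_7$ has two non-special rational points [PS, §4]. We do not treat even discriminants.

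**Corollary 1.2.** *For such a pair, $X^{pq}/w_q$ has a rational point if and only if*

- *$p\in\{3,7,11,19,43,67,163\}$ and $\left(\frac qp\right)=-1$, or*
- *$pq\in\{15,35,51,91,115,123,187,235,267,403,427\}$.*

In particular, in the non-ramified case with $q>245$, the curve has no rational point at all, whatever $p$ is.

Here is an outline of the proof. We follow Parent and Yafaev's adaptation of Mazur's method. A rational point $P$ lies above an exceptional edge $e$ of the dual graph at $p$, and we need a cycle made of Gross vectors which contains $e$ with multiplicity prime to $p$. Gillibert obtains one from a relation among Gross vectors of level $q$. In Section 2 we express the existence of such a cycle as the absence of a congruence between a theta series $\Theta_e$ and an old form.

In Section 3 we exclude these congruences. We use orders of vanishing at the cusps when $q$ is at most a certain multiple of $p$, and the Ramanujan bound on supersingular points in characteristic $p$ when $q$ is larger. The two ranges overlap.

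It remains to show that $P$ and $w_pP$ have the same reduction modulo $p$. This is done in Section 4, and replaces the component group and gonality estimates of [PY] and [Gi]. Jordan's Shimura covering [Jo] shows that the two reductions differ by a cube root of unity. A nontrivial root would produce further congruences, which are also excluded in Section 3.

## 2. Gross vectors

Throughout, $p,q$ are distinct odd primes, $Y=X^{pq}/w_q$, and $L$ is the unramified quadratic extension of $\mathbb Q_p$. Fourier expansions are written in $t=e^{2\pi i\tau}$. The operators $U_r$, $V_r$ and $T_r=U_r+rV_r$ act on all power series.

### 2.1. Exceptional edges of the Shimura graph

Fix a supersingular elliptic curve $E_0/\overline{\mathbb F}_q$, and put $\mathcal O=\operatorname{End}E_0$ and $H=\mathcal O\otimes\mathbb Q$. Let $\mathcal T$ be the tree of lattices in the rational $p$-adic Tate module of $E_0$. An oriented edge $b$ gives a pair $(E,C)$ with $C$ of order $p$, and the opposite edge gives the dual pair. The ring $R_b=\operatorname{End}(E,C)$ is an Eichler order of level $p$.

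Let $\tilde\Gamma=\mathcal O[1/pq]^\times/\mathbb Z[1/pq]^\times$. Two unoriented edges are $\tilde\Gamma$-equivalent exactly when their orders are isomorphic, that is, when the pairs agree up to duality and Frobenius. Let $\Gamma\subset\tilde\Gamma$ consist of the elements whose norm has even $p$-adic valuation. By Čerednik–Drinfeld [BC], $Y_{\mathbb Q_p}$ is the twist of $\Gamma\backslash\Omega$ by $L/\mathbb Q_p$ and $w_p$. Here $\Omega$ is the $p$-adic half-plane and $w_p$ is induced by $\tilde\Gamma/\Gamma$.

The *length* $|b|$ is the order of the stabilizer $\Gamma_b$. Torsion elements of $\tilde\Gamma$ have order dividing $6$, since an element of order $4$ has norm in $2\mathbb Q^{\times2}$. The group $\Gamma_b$ maps to $\mathbb F_p^\times$ with kernel a $p$-group. Hence $|b|$ divides $6$, and it divides $2$ if $p\equiv2\pmod 3$.

The following description is essentially due to Ogg [O2]; see also [JL].

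**Proposition 2.1.** *Let $P\in Y(\mathbb Q)$. Then $\left(\frac qp\right)=-1$, and $P$ lies above the midpoint of an edge $e$ of even length, reversed by an involution $\pi\in\tilde\Gamma$. One of the following holds.*

1. *(Ramified case.) $p\equiv3\pmod4$ and $H=K+jK$, with $K=\mathbb Q(\pi)$, $\pi^2=-p$ and $j^2=-q$. The order $R_e$ is either $R_1=O_K+jO_K$, or the left order $R_2$ of the right $R_1$-ideal $I=\{\alpha+j\beta:\alpha\equiv\beta\bmod 2\}$.*
2. *(Non-ramified case.) $p\equiv1$ and $q\equiv3\pmod4$, and $R_e\simeq\mathbb Z[i,\frac{1+\pi}2]$, with $\pi^2=-pq$ and $i\pi=-\pi i$.*

*Proof.* For $\left(\frac qp\right)=-1$ see [RSY, Thm 3.1]. The image of $P$ in $\Gamma\backslash\mathcal T$ is fixed by $w_p$, so it is the midpoint of an edge $e$ reversed by $\tilde\Gamma$. Choose a coordinate $z$ in which $e$ is the annulus $|p|<|z|<1$. The value of $\prod_{g\in\Gamma_e}g^*z$ at $P$ lies in $L$ and has valuation $|e|/2$, so $|e|$ is even.

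The stabilizer of the midpoint in $\tilde\Gamma$ therefore contains a Klein four-group. This group is generated by anticommuting $\iota,\pi\in R_e$, with $\iota^2\in\{-1,-q\}$ and $\pi^2\in\{-p,-pq\}$. Since $H$ ramifies at $q$, we may assume that $(\iota^2,\pi^2)$ is $(-q,-p)$ or $(-1,-pq)$. The Hilbert symbols at $p$ and $q$ give the congruences.

The order $\mathbb Z[\iota,\pi]$ has reduced discriminant $4pq$, so $R_e$ is determined by a vertex of the tree at $2$ fixed by $\iota$ and $\pi$. In the second case $i$ fixes two vertices, and they are conjugate under $1+i$. In the first case $\pi$ fixes the vertices whose order meets $K$ in conductor $1$ or $2$. Among these, $j$ fixes only that of $R_1$ and its neighbour $R_2$. ∎

Choose $z$ so that $\pi z=\rho/z$ with $\rho\in p\mathbb Z_p^\times$, and put
$$u=\pm\rho^{-|e|/2}\prod_{g\in\Gamma_e}g^*z .$$
This identifies the part of $Y_L$ above the midpoint of $e$ with the circle $|u|=1$. On it $w_p$ acts by $u\mapsto u^{-1}$, and the $\mathbb Q_p$-points are the $u\in L$ of norm $1$.

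### 2.2. Theta series of Gross vectors

For pairs $a,b$ put $\Theta(a,b)=\sum_{\phi\in\operatorname{Hom}(a,b)}t^{\deg\phi}\in M_2(\Gamma_0(pq))$. In each case we choose a Gross vector $\gamma$, invariant under duality and Frobenius, and put $\Theta_b=\Theta(\gamma,b)$. This form depends only on the $\tilde\Gamma$-orbit of the unoriented edge $b$, and it satisfies $\Theta_b|w_q=-\Theta_b$.

**Ramified case.** Let $e_1,e_2$ be edges with orders $R_1,R_2$. Let $\chi$ be the character of $K$ and $w=|O_K^\times|$. For each ideal class $[\mathfrak a]$ define $e^{\mathfrak a}$ by $\operatorname{Hom}(e^{\mathfrak a},e_1)\simeq R_1\mathfrak a$, and take $\gamma=\frac2w\sum e^{\mathfrak a}$. We have $R_1\mathfrak a=\mathfrak a+j\mathfrak a$, and $\operatorname{Hom}(e^{\mathfrak a},e_2)\simeq I\mathfrak a$ is the sublattice $\alpha\equiv\beta\bmod2\mathfrak a$. Let $\mathrm{Eis}=a_0+2\sum_{n\ge1}\sum_{d|n}\chi(d)t^n$ be the Eisenstein series of weight one. Then
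$$\Theta_{e_1}=\mathrm{Eis}+2t^q+2w\,t^{q+1}+O(t^{q+2}),\tag{1}$$
$$\Theta_{e_2}=V_2\mathrm{Eis}+2\sum_{x+y\text{ odd}}t^{(x^2+py^2+q)/2}+O(t^{q+1}).\tag{2}$$

**Non-ramified case.** Take $E_0$ of invariant $1728$, so that
$$\mathcal O=\{\tfrac12(\alpha+\beta j):\alpha,\beta\in\mathbb Z[i],\ \alpha\equiv\beta\bmod2\},\qquad j^2=-q.$$
Embed $\mathbb Z[i]$ in $\mathbb Z_p$, and let $\alpha+\beta j$ act on $\Lambda=\mathbb Z_p^2$ by $\begin{pmatrix}\alpha&-q\beta\\ \bar\beta&\bar\alpha\end{pmatrix}$. The edges $b_s$ at $E_0$ are indexed by $s\in\mathbb P^1(\mathbb F_p)$. We take $e=b_0$, $u=z^2/\rho$ and $\gamma=b_0+b_\infty$.

For $\nu\in\mathbb Z[i]/2$, the series $\theta_\nu=\sum_{\alpha\equiv\nu}t^{\mathrm N\alpha/4}$ has weight one on $\Gamma(4)$. Put $\Psi_{a,b}=\sum_\nu\theta_\nu(a\tau)\theta_\nu(b\tau)$. The matrix above shows that
$$\Theta_e=\Psi_{1,pq}+\Psi_{p,q}.\tag{3}$$
The theta series of $\mathcal O$ is $\Psi_{1,q}$.

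**Definition 2.2.** Let $M$ be the group of $F\in M_2(\Gamma_0(pq))$ with $F|w_q=-F$ and with integer coefficients. For $p=3$ we allow a constant term in $\frac13\mathbb Z$. Let $M^{\rm old}$ consist of the elements $(1+pV_p)g$ of $M$ with $g\in M_2(\Gamma_0(q))$. A form is *old modulo $n$* if it lies in $M^{\rm old}+nM$.

The group $M/M^{\rm old}$ is free. Each $g$ above satisfies $g|w_q=-g$, and its nonconstant coefficients are integers.

A *cycle* is an element of $H_1(\Gamma\backslash\mathcal T,\mathbb Z)$. We view it as a $\Gamma$-invariant harmonic cocycle $c$ whose multiplicities $c(b)/|b|$ are integers. We call it a *winding cycle* if its $f$-component vanishes for every newform $f$ with $L(f,1)=0$.

**Proposition 2.3.** *Let $\lambda:M/M^{\rm old}\to\mathbb Z$ be linear. Orient the edges from even to odd vertices, and put $c_\lambda(b)=\lambda(\Theta_b)$. Then $6c_\lambda$ is a winding cycle. So is $2c_\lambda$ if $p\not\equiv1\pmod3$.*

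*Proof.* A homomorphism $E\to E'$ sends $C$ into exactly one subgroup $C'$ of order $p$, unless it kills $C$. Hence
$$\sum_{C'}\Theta\big((E,C),(E',C')\big)=\Theta(E,E')+pV_p\Theta(E/C,E').$$
As $\gamma$ is self-dual, the sum of the $\Theta_b$ around a vertex lies in $M^{\rm old}$. So $c_\lambda$ is harmonic.

Integrality of the multiplicities follows from the bounds on $|b|$ when $p\ge5$. When $p=3$, an element of order $3$ fixing $b$ permutes the other three edges at an endpoint, so $3\mid c_\lambda(b)$.

Finally, $c_\lambda$ is a combination of the Eisenstein vector and of images of $\gamma$ under Brandt operators. By Waldspurger's theorem [Wa], the $f$-component of the Gross vector $\gamma$ vanishes if $L(f,1)=0$. ∎

We need one more series in the non-ramified case. Put $k=1$ if $p>5$, and $k=2$ if $p=5$. For $s\in(\mathbb Z/p^k)^\times$ let $b_s$ be the edge corresponding to the disc $s+p^k\mathbb Z_p$. Define
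$$\Theta'=\sum_{s\in(\mathbb Z/p^k)^\times}s^{-2}\Theta_{b_s}\in M/p^kM,\qquad \mathcal E=\frac12\sum_{\alpha\equiv1\,(2)}\alpha^{p^{k-1}(p-1)-2}\,t^{\mathrm N\alpha/4},$$
$$\Phi=\mathcal E(\tau)\eta^6(q\tau)+q^{-2}\eta^6(\tau)\mathcal E(q\tau).$$

**Proposition 2.4.** *If $p>5$, then $\Theta'\equiv8\Phi\pmod p$. If $p=5$, then modulo $25$ we have $\mathcal E\equiv\eta^6/E_4$ and $\Theta'\equiv8U_5\Phi+5V_5g'$, for some integral $g'\in M_2(\Gamma_0(q))$.*

*Proof.* For $\phi=\frac12(\alpha+\beta j)$ we have $\phi(0)=-q\beta/\bar\alpha$ and $\phi(\infty)=\alpha/\bar\beta$. Sum $\phi(\xi)^{-2}t^{\deg\phi}$ over $\xi\in\{0,\infty\}$ and over those $\phi$ for which numerator and denominator are $p$-adic units. The classes $\nu=0,1+i$ contribute nothing, being stable under $i$. Since $\eta^6=\frac12\sum_{\alpha\equiv1}\alpha^2t^{\mathrm N\alpha/4}$, the other two classes give $8\Phi$ modulo $p^k$.

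For $p>5$ this sum is $\Theta'$, because a $\phi$ killing the line $\xi$ is counted with weight $\sum s^{-2}=0$.

For $p=5$ put $\Lambda_s^n=\mathbb Z_5(s,1)+5^n\Lambda$, and let $v_\xi$ be a primitive vector on the line $\xi$. Then $\Theta(b_\xi,b_s)$ counts the $\phi$ with $\phi\Lambda\subset\Lambda_s^1$ and $\phi v_\xi\in\Lambda^2_s$, with exponent $\deg\phi/5$. There are two kinds of terms.

- If $\phi v_\xi\notin5\Lambda$, the conditions mean that $s\equiv\phi(\xi)$ and $5\mid\deg\phi$. These terms give $8U_5\Phi$.
- Otherwise they mean that $\phi$ maps $\Lambda+\frac15\mathbb Z_5v_\xi$ into $\Lambda^1_s$. This depends only on $s$ modulo $5$, and these terms give $5V_5g'$.

The quotient $\mathcal E/\eta^6$ lies in the two-dimensional space $M_{16}(\mathrm{SL}_2(\mathbb Z))$. Modulo $25$, both $\mathcal E$ and $\eta^6E_4^4$ begin with $t^{1/4}(1+4t)$, so they are congruent. Finally $E_4^5\equiv1$. ∎

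## 3. Congruences with old forms

**Lemma 3.1.** *Let $\ell\nmid2q$ be prime. Let $h$ be a $w_q$-eigenform of weight $2$ and level $q$, $2q$ or $4q$, with integer coefficients, and nonzero modulo $\ell$. Its order at $\infty$ modulo $\ell$ is at most $\frac{q+1}{12}$, $\frac{q+1}4$ or $\frac{q+1}2$ respectively. In case of equality, its only zeros modulo $\ell$ are $\infty$ and $w_q\infty$.*

*Proof.* The orders at these two cusps are equal, and the divisor of $h$ has degree twice the stated bound. ∎

**Proposition 3.2.** *In the ramified case, $\Theta_e$ is not old modulo any prime $\ell\nmid 2q$, except possibly when $p=\ell=3$ and $e=e_1$. In that case it is not old modulo $9$.*

*Proof.* Suppose $\Theta_e\equiv(1+pV_p)g$.

Let $e=e_1$. The operator $\mathcal P=U_2+\chi(2)V_2-1-\chi(2)$ kills $\mathrm{Eis}$ and the constants, and commutes with $V_p$. By (1), the form $\mathcal Pg$ of level $2q$ is congruent to $2w\,t^{(q+1)/2}+\cdots$. This contradicts Lemma 3.1. In the exceptional case $2w=12$, and we apply the lemma to $\mathcal Pg$ and then to $\mathcal Pg/3$.

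Let $e=e_2$, and put $h=\frac12\big(g(\tau)-g(\tau+\frac12)\big)$, of level $4q$. By (2), its order modulo $\ell$ is at least $(q+1)/2$. If $h\not\equiv0$, then equality holds, so $q\equiv1\pmod 4$. Since $x^2+py^2\neq5$, we get $h\equiv4t^{(q+1)/2}(1+O(t^4))$. Let
$$F=\sum_{n\text{ odd}}\sigma_1(n)t^n\in M_2(\Gamma_0(4)).$$
Then $h^2$ has the same divisor modulo $\ell$ as $F(\tau)F(q\tau)=t^{q+1}(1+4t^2+\cdots)$. The two forms are not proportional, so in fact $h\equiv0$.

The matrices $\left(\begin{smallmatrix}2&1\\0&2\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}4&0\\0&1\end{smallmatrix}\right)$ lie in the same double coset of $\Gamma_0(q)$. So $g-4V_4g$ is the expansion of $2h$ at another cusp, and it also vanishes modulo $\ell$. Hence $a_2(g)\equiv0$. But $a_2(\Theta_{e_2})$ equals $2$, or $6$ if $q=3$. ∎

*For the rest of this section we are in the non-ramified case, with $(p,q)\ne(5,3)$.*

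**Lemma 3.3.** *Assume $q+1<12p$. Then $\Theta_e$ is not old modulo $p$. If $p\equiv2$ and $q\not\equiv1\pmod3$, it is not old modulo $3$ either.*

*Proof.* Suppose $\Theta_e\equiv(1+pV_p)g\pmod\ell$. If $q=3$, then $a_1(g)\equiv a_2(g)\equiv4$, whereas every form of level $3$ has $a_2=3a_1$. So assume $q\geq7$.

Put $m=(q+1)/4$ and $f=g-\Psi_{1,q}$. Write $\theta=\sum_{\alpha\in\mathbb Z[i]}t^{\mathrm N\alpha}=1+4\sum r(n)t^n$. Separate the terms with $\beta=0$ in (3). Apart from constant terms, we obtain
$$f\equiv(1-p)(1+pV_p)^{-1}V_p\theta+R,\tag{4}$$
$$R=-8\sum_{n\ge0}r(4n+1)t^{m+n}+8t^{m+(p-1)/4}+O\big(t^{\min(2m,\,m+p+1)}\big).$$

Apply $T_2-3$, which kills constants. As $(T_2-3)\theta=2(V_2-1)\theta$, the first term of (4) gives $8(p-1)t^p+\cdots$. The second gives a series of order $\lceil m/2\rceil$, with leading coefficient $-8$ or $-16$.

If the two orders coincide, the leading coefficients add up to $8(p-2)$ for $m=2p$, and to $8(p-3)$ for $m=2p-1$. Neither is divisible by $p$. The second is prime to $3$, and the first case cannot occur for $\ell=3$, since then $3\mid m$. So $(T_2-3)f$ has order $\min(p,\lceil m/2\rceil)>(q+1)/12$ modulo $\ell$. This contradicts Lemma 3.1. ∎

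**Lemma 3.4.** *Assume $p\equiv q\equiv2\pmod 3$. Then $\Theta_e$ is not old modulo $3$ in each of the following cases: $p=17$; $p\ge29$ and $q+1<27p$; $(p,q)=(5,83)$.*

*Proof.* Suppose it is, and keep the notation above. The constant terms give $(p+1)a_0(g)\equiv2\pmod3$. The series $1$ is not a form of weight $2$ and level $q$ modulo $9$ [Ma, II.5.6, II.5.9], so $3a_0(g)$ is $3$-integral. Hence $9\nmid p+1$, which settles $p=17$.

In the other cases put $d=(q+1)/12$. By Lemma 3.3 we may assume $p\le d<9p/4$. Let $h=(2T_2-T_3-2)f$. We have
$$(2T_2-T_3-2)\theta=4(V_2-V_3)\theta=O(t^2).$$
Also $r(1),r(13),r(25)$ are $1,2,3$. For $p\ge29$, formula (4) therefore gives
$$h\equiv\sum_{n\ge2}c_nt^{np}+8t^d+16t^{d+1}+24t^{d+2}+O(t^{d+3})\pmod 3$$
for certain integers $c_n$. For $(5,83)$ it gives $h\equiv8t^7+16t^8+O(t^9)$. In both cases $h$ has order greater than $8d/9$ modulo $3$.

Consider the function $h/\big(\eta^2(\tau)\eta^2(q\tau)\big)$ on $X_0(q)_{\mathbb F_3}$. Its poles lie at the two cusps, and its degree is less than $2d/9$. Following Ogg [O1], we count supersingular points. There are at least $2d$ of them, all rational over $\mathbb F_9$, and the function takes at most nine values on them. It is therefore constant.

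So the coefficients of $t^d,t^{d+1},t^{d+2}$ in $h$ form a multiple of $(1,-2,-1)$. Modulo $3$, the triple $(8,16,24)$ differs from each such multiple in two places, while at most one of the three exponents is divisible by $p$. This is a contradiction. For $(5,83)$ the first two coefficients already give one. ∎

We now turn to large $q$.

**Lemma 3.5.**

1. *If $\Theta_e$ is old modulo $p$, then $q+2<\dfrac{20(p^2-1)}{2p-3}$.*
2. *If $p>5$ and $\Theta'-\kappa\Theta_e$ is old modulo $p$ for some $\kappa$, then $q+2<\dfrac{24(p-1)^2}{p-5}$. For $p\geq 29$ this implies $q+1<27p$.*

*Proof.* Modulo $p$, formula (3) becomes
$$\Theta_e\equiv\sum_\nu\big(\theta_\nu(\tau)^p\theta_\nu(q\tau)+\theta_\nu(\tau)\theta_\nu(q\tau)^p\big).\tag{5}$$
This is a form of weight $p+1$, and so is $\Phi$ for $p>5$. If such a form is old modulo $p$, it is a multiple of the Hasse invariant, so it vanishes at every supersingular point.

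The curve $X(4)_{\overline{\mathbb F}_p}$ has $2(p-1)$ supersingular points $x$. Give each underlying curve its model over $\mathbb F_{p^2}$ with Frobenius $-p$. The lines of invariant differentials carry Hermitian forms $Q$ with $Q(\phi^*\omega)=\deg\phi\cdot Q(\omega)$ for all isogenies $\phi$. For $a\in\mathbb F_p^\times$ let $\Sigma_a$ be the set of pairs $(x,\pm\omega)$ with $Q(\omega)=a$. It has $p^2-1$ elements, in fibres of size $(p+1)/2$ above the points $x$.

A $q$-isogeny $\phi$ sends $(x,\omega)$ to $(y,\omega')$. Here $\omega'=\hat\phi^*\omega$, and the level structure $(P_1,P_2)$ becomes $(q^{-1}\phi P_1,\phi P_2)$. The corresponding value of a form $F(\tau)F'(q\tau)$ is $F(x,\omega)F'(y,\omega')$. Summing over $\phi$ defines an operator $T$ of degree $q+1$, from functions on $\Sigma_1$ to functions on $\Sigma_q$.

These two sets are fibres of the reduced norm on a double coset space of the definite quaternion algebra of discriminant $p$, and $T$ is the Hecke operator at $q$ up to a permutation [Se]. A function of sum zero on $\Sigma_1$ is orthogonal to the one-dimensional automorphic representations. By Jacquet–Langlands and the Ramanujan bound in weight $2$, the operator $T$ has norm at most $2\sqrt q$ on such functions.

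Fix $(x,\pm\omega)\in\Sigma_1$, and let $n$ be the image under $T$ of its characteristic function. Let $\bar n$ be the average of $n$ along the fibres. Since $T$ commutes with averaging,
$$\|n\|^2\le\frac{(q+1)^2}{p^2-1}+4q,\qquad \|n\|^2-\|\bar n\|^2\le4q\,\frac{p-1}{p+1}.\tag{6}$$
We parametrize the fibre above $y$ by $\zeta^{-1}\omega'$, with $\zeta\in\mu_{p+1}/\pm1$.

(1) On this fibre, (5) has the form $c_1\zeta+c_{-1}\zeta^{-1}$, with $c_1=\sum_\nu\theta_\nu(x,\omega)^p\theta_\nu(y,\omega')$. We have $\theta_1=\theta_i$, and the $\theta_\nu$ embed $X(4)$ as the conic $\theta_0\theta_{1+i}=\theta_1^2$. The equation $c_1=0$ is a tangent to this conic, so it holds for at most one $y$. Every other fibre contains at most one zero. Thus the support of $n$ has at most
$$2(p-1)-1+\tfrac{p+1}2=\tfrac52(p-1)$$
points. By Cauchy–Schwarz, $\|n\|^2\ge\frac{2(q+1)^2}{5(p-1)}$, and (6) gives the bound.

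(2) The form $\mathcal E$ is nonzero of weight $p-2$, so we can choose $x$ with $\mathcal E(x)\ne0$. On each fibre, $\Theta'-\kappa\Theta_e$ has the form
$$c_3\zeta^3+c_1\zeta+c_{-1}\zeta^{-1}+c_{-3}\zeta^{-3},\qquad c_3=8\,\mathcal E(x,\omega)\,\eta^6(y,\omega')\ne0.$$
So $n$ is supported on at most three points of each fibre, and $\|n\|^2\ge\frac{p+1}6\|\bar n\|^2$. Since $\|\bar n\|^2\ge(q+1)^2/(p^2-1)$, the second inequality in (6) gives the bound. For $p\ge29$ this bound is at most $24p+88\le27p+1$. ∎

**Corollary 3.6.** *The form $\Theta_e$ is not old modulo $p$.*

*Proof.* Suppose it is. For $p\ge13$, Lemma 3.5 gives $q+1<12p$. For $p=5$ it gives $q\le66$, hence $q\le47$, because $q\equiv3,7\pmod{20}$. In both cases Lemma 3.3 applies. ∎

**Lemma 3.7.** *If $p=5$ and $\Theta'-\kappa\Theta_e$ is old modulo $25$ for some $\kappa$, then $q<100$.*

*Proof.* Since $q^2\equiv-1\pmod5$, Proposition 2.4 gives $\Theta'\equiv0\pmod5$. So $5\mid\kappa$, by Corollary 3.6.

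Let $W=W(\overline{\mathbb F}_5)$. We regard forms of weight $2$ as differentials on the ordinary locus of $X_0(q)$ over $W/25$, and compute residues after adding a level $4$ structure. If $\varphi$ is the canonical lift of Frobenius, then $U_5=\varphi_*$ and $5V_5=\varphi^*$ [Ka]. So $U_5$ permutes the supersingular residues by Frobenius. For holomorphic $g$ of level $q$, both $g$ and $5V_5g$ have zero supersingular residues. By Proposition 2.4,
$$8\operatorname{res}_s\Phi\equiv\kappa\operatorname{res}_{s^{(5)}}\Theta_e\pmod{25}\tag{7}$$
at every supersingular point $s$.

Suppose $q>100$. Then $5$ is inert in the imaginary field $\mathbb Q(\sqrt{100-q})$. So the supersingular curve $E/\overline{\mathbb F}_5$ has an endomorphism $\beta$ of degree $q$ and trace $20$. Take $s=(E,\ker\beta)$.

*The right side of (7) vanishes.* We have $w_qs=(E,\ker(\beta-20))$. The isogenies $\beta$ and $\beta-20$ agree on $E[4]$, and their duals agree on differentials. By (5), the residues of $\Theta_e$ modulo $5$ at $s$ and $w_qs$ are equal. They are also opposite, so they are zero. The residue at $s^{(5)}$ is then zero too.

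*The left side does not.* We may take
$$\Phi=\Phi_1-\Phi_1|w_q,\qquad \Phi_1=\eta^6(\tau)\eta^6(q\tau)/E_4(\tau).$$
At a zero of $E_4$, the residue of $\Phi_1$ is $-3\eta^6(\tau)\eta^6(q\tau)/E_6(\tau)$. Its fourth power is $Cf$, where $C$ is a constant unit and $f=q^6\Delta(q\tau)/\Delta(\tau)$. Note that $f|w_q=1/f$.

Write the deformation space of $E$, and hence of $s$, as $\operatorname{Spf}W[[z]]$, with $E_4=0$ at $z=0$. Division by $\ker\beta$ gives an automorphism $z\mapsto z'$ of this disc. It fixes the canonical CM lift $z_\beta\in5W$, where its derivative is $(\beta/\bar\beta)^{\pm1}\equiv-1\pmod 5$. So $z'$ vanishes at a point $z_2\equiv2z_\beta\pmod{25}$.

Thus $\operatorname{res}_s\Phi=r_1+r_2$, with $r_1^4=Cf(0)$ and $r_2^4=C/f(z_2)$. As $f$ is a unit of $W[[z]]$,
$$(r_1/r_2)^4=f(0)f(z_2)\equiv f(z_\beta)^2=(\beta/\bar\beta)^{\pm12}=(1-20/\bar\beta)^{\pm12}\not\equiv1\pmod{25}.$$
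Hence $r_1+r_2\not\equiv0\pmod{25}$, which contradicts (7). ∎

## 4. Rational points on Shimura curves

Let $P\in Y(\mathbb Q)$. From now on $e$ is its edge and $u$ its coordinate.

**Lemma 4.1.** *We have $u^6\equiv1\pmod p$. If $p\equiv2$ and $q\equiv1\pmod3$, then either $p=11$ and $P\equiv w_pP\pmod3$, or $p=5$ and $q\equiv7\pmod{24}$.*

*Proof.* Let $O_B$ be a maximal order of discriminant $pq$, with two-sided primes $\mathfrak P,\mathfrak Q$. Let $X_1$ classify $O_B$-abelian surfaces $\mathcal A$ together with a subgroup of order $p$ of the $\mathbb F_{p^2}$-line $\mathcal A[\mathfrak P]$. Then $Y_1=X_1/w_q\to Y$ is Galois, with group $D=\mathbb F_{p^2}^\times/\mathbb F_p^\times$. The involution $w_p$ lifts to $Y_1$ over $\mathbb Q$ and inverts $D$.

*At $p$.* The pull-back of $Y_1$ to $\Omega$ is the quotient by $\mathbb F_p^\times$ of Drinfeld's first étale covering [BC, III.5]. Over the annulus of an edge, each geometric component of Drinfeld's covering is obtained by extracting a $(p+1)$-th root of $z$ [Te]. So the geometric monodromy of the pull-back has index $2$ in $D$.

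Points above the midpoint of $e$ have $p$-groups as stabilizers in $\Gamma$. Hence $Y_1$ is étale over the circle $|u|=1$, and is given there, over $L$, by an equation $y^{p+1}=cu^n$. The monodromy shows that $\gcd(n|e|,p+1)=2$, so $n$ is prime to $(p+1)/2$.

The fibre above $P$ defines a character $\psi:G_{\mathbb Q}\to D\simeq\mu_{p+1}$. Its local component satisfies
$$\psi_p(\mathrm N_{L/\mathbb Q_p}x)=(cu^n,x)\qquad(x\in L^\times),$$
where the right side is the Hilbert symbol of order $p+1$. The same formula applies to the $\mathbb Q_p$-point $u=1$. That point is fixed by $w_p$, so its character has order at most $2$. This gives $(c,x)^2=1$ for all $x$, and $(c,p)=1$. Therefore $\psi^2$ is unramified at $p$, and
$$\psi_p(p)^2\equiv u^{\pm2n}\pmod p.\tag{8}$$

*Away from $p$.* Let $\mathcal A/\overline{\mathbb Q}$ lie above $P$. It has good reduction $\bar{\mathcal A}$ at any place above a prime $r\neq p$. Let $\sigma$ be in the inertia group. Then ${}^\sigma\!\mathcal A$ is isomorphic to $\mathcal A$ or to $\mathcal A/\mathcal A[\mathfrak Q]$. Reduction gives an $O_B$-endomorphism $\phi$ of $\bar{\mathcal A}$, with kernel $0$ or $\bar{\mathcal A}[\mathfrak Q]$, which acts on the subgroups of $\bar{\mathcal A}[\mathfrak P]$ by $\psi(\sigma)^{\pm1}$.

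Let $a$ be the trace of $\phi$ and $N\in\{1,q\}$ its norm. Its image $\zeta\in\mu_{p+1}$, under the map $x\mapsto x^{p-1}$ on $D$, satisfies
$$\zeta+\zeta^{-1}+2\equiv a^2/N\pmod p.\tag{9}$$
Now $\phi^2/N$ is a root of unity and $N$ is odd. So $a^2/N\in\{0,1,3,4\}$ and $\zeta^6=1$. Thus $\psi^6$ is unramified at every prime, hence trivial, and (8) gives $u^6\equiv1$.

*At $3$.* Suppose $p\equiv2$ and $q\equiv1\pmod3$. A Frobenius element at $3$ gives in the same way an endomorphism $\phi$ of norm $N\in\{3,3q\}$ satisfying (9). Its action on the Tate modules shows that neither $p$ nor $q$ splits in $\mathbb Q(\phi)$. This excludes $\mathbb Q(\sqrt{-3})$ and $\mathbb Q(\sqrt{-3q})$, and it forces $q\mid a$ when $N=3q$.

Since $a^2<4N$, we get $3a^2/N\in\{1,4,7\}$, the last value only for $q=7$. By (9), this number is congruent to $0$, $3$, $9$ or $12$ modulo $p$. Two possibilities remain.

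- $p=11$ and $a=\pm1$. Then $2\phi-a$ has square $-11$ and kernel $\bar{\mathcal A}[\mathfrak P]$, so $P\equiv w_pP\pmod 3$.
- $p=5$, and either $q=7$ or $q$ is inert in $\mathbb Q(\sqrt{-2})$. Then $q\equiv7\pmod{24}$. ∎

Let $J=\operatorname{Jac}Y$, and let $A$ be its optimal quotient attached to the newforms with $L(f,1)\neq0$. By Kolyvagin–Logachev [KL], $A(\mathbb Q)$ is finite. Let $\delta\in A(\mathbb Q)$ be the image of $(P)-(w_pP)$.

Over $L$, the variety $J$ is uniformized by the torus whose characters are the cycles. The character $c$ is evaluated on divisors by a theta function $\vartheta_c$ [vdP]. The characters of the torus uniformizing $A$ form a subgroup of finite index of the winding cycles [Ri, §4]. The next proposition is our form of the criterion of Parent and Yafaev.

**Proposition 4.2.** *For every winding cycle $c$, the number $\zeta_c=\vartheta_c(u)/\vartheta_c(u^{-1})$ is a root of unity, congruent to $u^{2c(e)/|e|}$ modulo $p$. If $u^2\equiv1\pmod p$ and some winding cycle has $c(e)/|e|$ prime to $p$, then $P=w_pP$.*

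*Proof.* On the circle, $\vartheta_c$ is a constant times $u^{c(e)/|e|}(1+pF(u))$, with $F\in\mathbb Z_p\langle u,u^{-1}\rangle$. So $\delta$ lifts to an integral point of the torus of $A$. The integral points inject into $A(L)$, so this lift has finite order. This proves the first assertion.

If $u^2\equiv1$, then $\zeta_c\equiv1$, and so $\zeta_c=1$. When $p\nmid c(e)/|e|$, the function $\vartheta_c$ is injective on each residue disc. Hence $u=u^{-1}$. ∎

**Lemma 4.3.** *Suppose $u^2\not\equiv1\pmod p$. Then $p\equiv2\pmod3$. If moreover $q\not\equiv1\pmod3$ or $p=11$, then $\Theta_e$ is old modulo $3$.*

*Proof.* By Lemma 4.1, $u^2$ reduces to an element of order $3$ of $\mu_{p+1}$. So $p\equiv2\pmod 3$, and $3\delta=0$ by Proposition 4.2.

We use the following remark twice. Consider an optimal quotient of an abelian variety with split toric reduction, over a local field not containing $\mu_3$. Then the map on cocharacter lattices is surjective after tensoring with $\mathbb Z_3$. Indeed, the map on $3$-adic Tate modules is surjective, and the toric part of each is the image of $\sigma-1$, for any $\sigma$ acting nontrivially on $\mu_3$.

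We claim that $\delta=0$. If $p=11$ and $q\equiv1\pmod3$, this follows from Lemma 4.1, because rational torsion injects modulo $3$.

So suppose that $q\not\equiv1\pmod 3$ and $\delta\ne0$. As $w_q=1$ on $J$, the variety $J$ has split toric reduction at $q$. Since $\mu_3\not\subset\mathbb Q_q$, the point $\delta$ is nonzero in the component group of $A$ at $q$. By the Eichler–Shimura relation it is killed by
$$\mathfrak m=(3,\ w_p+1,\ T_r-r-1\text{ for }r\nmid6pq).$$
By the remark, $\mathfrak m$ lies in the support of the component group of $J$ at $q$, and hence of that of $\operatorname{Jac}X^{pq}$.

This last group is $Z^*/Z$, with the following notation [Ri, §4]. Let $\mathcal L$ be the free group on $q$-isogenies of supersingular curves in characteristic $p$. Then $Z\subset\mathcal L$ is the kernel of the source and target maps, and $w_p$ acts by Frobenius. No edge has length $3$, apart from a single Frobenius-invariant edge when $q=3$.

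After tensoring with $\mathbb Z_3$, the $(-1)$-eigenspace $\mathcal L^-$ of $w_p$ is therefore unimodular. So $(Z^*/Z)^-$ is a quotient of $\mathcal L^-/Z^-$. That module embeds in two copies of the degree zero divisors on the supersingular points in characteristic $p$. Thus $\mathfrak m$ gives an Eisenstein maximal ideal of level $p$ and residue characteristic $3$. By Mazur [Ma, II.9.7, II.14.1] this requires $3\mid p-1$, which is false. The claim follows.

Apply the remark at $p$, to the untwisted curve $\Gamma\backslash\Omega$. The characters of the torus of $A$ then have index prime to $3$ in the winding cycles. As $\delta=0$, every $\zeta_c$ has order prime to $3$, and so $3\mid c(e)$. By Proposition 2.3, $3\mid\lambda(\Theta_e)$ for all $\lambda$. ∎

**Lemma 4.4.** *In the non-ramified case, if $u^2\not\equiv1\pmod p$, then $\Theta'-\kappa\Theta_e$ is old modulo $p^k$ for some $\kappa\in\mathbb Z_p$.*

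*Proof.* Let $c=6c_\lambda$, and let $\mu$ be the associated measure on $\mathbb P^1(\mathbb Q_p)$, so that $d\log\vartheta_c=\int\frac{dz}{z-s}\,d\mu(s)$. Put $m_n=\int_{|s|\ge1}s^{-n}d\mu\in\mathbb Z_p$. The measure is invariant under $s\mapsto-s$ and changes sign under $s\mapsto\rho/s$. Expanding on the annulus, we get
$$0=\log\zeta_c=c(e)\log u-\sum_{n\ge1}\frac{\rho^nm_{2n}}n\,(u^n-u^{-n}).$$
Here $u-u^{-1}$ is a unit and $p\mid\log u$. For $p=5$ we also have $m_4\equiv\mu(\mathbb Z_5^\times)=-2c(e)\pmod5$.

Dividing by $\rho(u-u^{-1})$ gives $m_2\equiv\kappa\,c(e)\pmod{p^k}$, with $\kappa$ independent of $\lambda$. We have $\kappa\in\mathbb Z_p$ because $u$ has norm $1$. Since $m_2\equiv\pm6\lambda(\Theta')\pmod{p^k}$, with a fixed sign, the lemma follows. ∎

We can now prove the main theorem, which we state again.

**Theorem 4.5.** *If $p,q$ are distinct odd primes and $(p,q)\ne(5,3),(5,7)$, then every $P\in(X^{pq}/w_q)(\mathbb Q)$ satisfies $P=w_pP$.*

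*Proof.* By Propositions 2.3 and 3.2 and Corollary 3.6, some winding cycle has $c(e)/|e|$ prime to $p$. (For $p=3$ and $e=e_1$, note that $|e|=6$.) By Proposition 4.2, it suffices to show that $u^2\equiv1\pmod p$. Suppose not. Then $p\equiv2\pmod3$ by Lemma 4.3.

In the ramified case, $p\equiv11\pmod{12}$, so $q\neq3$. Lemmas 4.1 and 4.3 show that $\Theta_e$ is old modulo $3$. This contradicts Proposition 3.2.

In the non-ramified case, $p\equiv5\pmod{12}$. By Lemmas 4.4, 3.5 and 3.7, one of the following holds:

- $p=5$ and $7<q<100$;
- $p=17$;
- $p\ge29$ and $q+1<27p$.

In the first case $q\in\{23,43,47,67,83\}$, and none of these is $7$ modulo $24$. So Lemma 4.1 gives $q\not\equiv1\pmod3$ in all three cases. By Lemma 4.3, $\Theta_e$ is old modulo $3$. This contradicts Lemma 3.3 if $q+1<12p$, and Lemma 3.4 otherwise. ∎

*Proof of Corollary 1.2.* A fixed point of $w_p$ on $Y$ comes from a fixed point of $w_p$ or $w_{pq}$ on $X^{pq}$. By the theory of complex multiplication [GR, §5], the fixed points on $Y$ form the following Galois orbits:

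- one orbit of size $h(d)$ for each discriminant $d\in\{-p,-4p\}$ in which $q$ is inert;
- one orbit of size $h(d)/2$ for each discriminant $d\in\{-pq,-4pq\}$.

By the theorem, $Y(\mathbb Q)$ is the union of the orbits of size one. By the classification of orders of class number one and two, these correspond to
$$-d\in\{3,12,7,28,11,19,43,67,163\}$$
in the first family, and to
$$-d\in\{15,60,35,51,91,115,123,187,235,267,403,427\}$$
in the second. ∎
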